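\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Prop}[theorem]{Proposition}
\newtheorem{Lem}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newcommand{\wn}[1]{\|#1\|_w}

\begin{document}

\title{On Schauder bases of translates and of exponentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Absolutely continuous measures, Fourier frames, Olson--Zalik conjecture, Schauder bases, translates.}
\subjclass[2020]{Primary 42C30, 46B15; Secondary 42C15, 42A65.}

\begin{abstract}
We show that for every $1<p<\infty$ the space $L^p(\R^d)$ has a Schauder basis consisting of translates of a single function, which can be taken smooth and nonnegative. The case $p=2$ disproves the Olson--Zalik conjecture. It follows that there is a probability density, positive almost everywhere on $\R^d$, whose $L^2$ space has a Schauder basis of exponentials, although no such density admits a Fourier frame.
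\end{abstract}

\maketitle

\section{\bf Introduction}

A sequence $\{x_n\}_{n\geq1}$ in a Banach space is a \textit{Schauder basis} if every vector has a unique norm convergent expansion $\sum c_nx_n$. The partial sum projections are then uniformly bounded, and the supremum of their norms is the \textit{basis constant}. In a Hilbert space every Riesz basis is both a frame and a Schauder basis, but a Schauder basis need not be a frame.

Let $\varphi$ be a probability density on $\R^d$. A basic question is whether the functions in $L^2(\varphi\,dx)$ can be expanded in exponentials $e^{2\pi i\langle\lambda,\cdot\rangle}$. For frames the answer is known. Lai [L] proved for compactly supported $\varphi$ that a Fourier frame exists exactly when $\varphi$ is essentially bounded above and away from zero on $\{\varphi>0\}$. The compactness assumption was removed in [DL] (necessity) and [NOU] (sufficiency). In particular, a Fourier frame forces $\{\varphi>0\}$ to have finite Lebesgue measure. Lai also asked which densities admit Riesz or orthonormal bases of exponentials; see [OC], [W] for recent progress. Schauder bases behave differently. Babenko [B] showed that the density may have a power zero or pole, and Semenov [S] found an exponential Schauder basis on an interval that is not a Riesz basis.

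The extreme case, in which $\varphi>0$ almost everywhere on $\R^d$, is a well-known problem in another form. Write $\tau_\lambda g=g(\cdot-\lambda)$. If $\varphi=|\widehat g|^2$, the Fourier transform turns a system of exponentials in $L^2(\varphi\,dx)$ into a system of translates $\{\tau_{\lambda_n}g\}$ in $L^2(\R^d)$. In 1992 Olson and Zalik [OZ] proved that $L^2(\R)$ has no Riesz basis of translates, and conjectured that it has no Schauder basis of translates either. The question for $L^p(\R)$ is studied in [OSSZ] and [FOSZ].

Several results supported the conjecture. There are no frames of translates in $L^2(\R^d)$ [CDH], and no Schauder bases of translates with an integrable generator [DH]. There are no unconditional bases of translates in $L^p(\R)$ for any $p$ ([OSSZ], [FOSZ]). In the other direction, translates along a separated set can be complete in $L^p(\R)$ for every $p>1$ ([O], [OU]). The closest earlier work is that of Lev and Tselishchev ([LT1], [LT2]). For $p>(1+\sqrt5)/2$ they constructed \textit{Schauder frames} of separated translates of a nonnegative function, which give convergent expansions without uniqueness. To our knowledge, the existence of a basis has remained open for every $1<p<\infty$. Our main result settles it.

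\begin{theorem}\label{main}
Let $1<p<\infty$ and $d\geq1$. There exist a nonnegative function $g\in L^p(\R^d)\cap C^\infty(\R^d)$ and points $\lambda_1,\lambda_2,\ldots\in\R^d$ such that $\{\tau_{\lambda_n}g\}_{n\geq1}$ is a Schauder basis of $L^p(\R^d)$.
\end{theorem}

The range of $p$ is optimal, since $L^1(\R)$ has no Schauder basis of translates [OSSZ]. The theorem also gives a Schauder basis of nonnegative functions in $L^p$ for every $1<p<\infty$. Such bases were constructed for $p=1$ in [JS] and for $p=2$ in [FPT]. For absolutely continuous measures we obtain the following.

\begin{theorem}\label{measure}
For every $d\geq1$ there exist a probability density $\varphi$, positive almost everywhere on $\R^d$, and a separated sequence $\{\lambda_n\}$ such that $\{e^{2\pi i\langle\lambda_n,\cdot\rangle}\}_{n\geq1}$ is a Schauder basis of $L^2(\varphi\,dx)$. When $d=1$, one can take $\varphi$ arbitrarily close in $L^1$ to any given even probability density.
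\end{theorem}

Thus, for Schauder bases, a set of frequencies of finite Beurling density can serve a support of infinite measure.

We build the basis in finite blocks, each time changing $g$ slightly in two ways. First, we convolve $g$ with a discrete measure close to $\delta_0$ in $\ell^p$, so that a prescribed vector is approximated by a combination of distant translates. This is a device from Menshov representation theory, which was used for translates in [LT1] and [LT2]. Here a product of many such combinations lets us reach all $p>1$.

The translates obtained in this way have a very large basis constant. The second change repairs this. Using Kronecker's theorem, we add to $g$ a small, distant function whose translates record the weighted Haar coefficients of the coefficient sequence. The norm on the block then becomes a discrete Besov norm. As in Babenko's example, partial sums are uniformly bounded in this norm, while the massive cancellation needed for the approximation is still allowed.

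Section 2 contains the general lemmas. Theorem \ref{main} is proved in Section 3 and Theorem \ref{measure} in Section 4. Section 5 lists some questions.

\section{\bf General lemmas}

We fix $1<p<\infty$ and put $p'=p/(p-1)$. Until Section 4 the scalars are real. This is no loss, because a basis of real $L^p$ is also a basis of complex $L^p$.

We begin with the norm that will be placed on each block. Let $X$ be an ordered set with $\ell2^h$ elements. For $0\leq j\leq h$ let $\D_j$ be its partition into $2^j$ consecutive intervals of equal size. The members of $\D_h$ are called \textit{leaves}. For $I\in\D_j$ with $j<h$, let $H_I$ equal $1$ on the first half of $I$, $-1$ on the second half, and $0$ elsewhere. For $a\in\R^X$ let $\bar a$ be its mean, and put
$$
\Delta_Ia=\frac1{\#I}\sum_{x\in I}a_xH_I(x),\qquad a^{(j)}=\sum_{I\in\D_j}(\Delta_Ia)H_I .
$$
Then $a=\bar a+\sum_{j<h}a^{(j)}+a^\circ$, where $a^\circ$ has mean zero on every leaf. Given positive weights $w_I$ with $w_X=1$, define
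\begin{equation}\label{norm}
\wn{a}^p=|\bar a|^p+\sum_{j<h}\sum_{I\in\D_j}|w_I\Delta_Ia|^p+\sum_{I\in\D_h}\frac{w_I^p}{\ell}\sum_{x\in I}|a^\circ_x|^p .
\end{equation}

\begin{Lem}\label{tree}
Let $\sigma>0$, and suppose that $2^\sigma\leq w_I/w_{I'}\leq2^{1/2}$ whenever $I'$ is a half of $I$. Then $\wn{a\one_S}\leq C(p,\sigma)\wn a$ for every initial segment $S$ of $X$.
\end{Lem}

\begin{proof}
Let $I_0\supset\dots\supset I_h$ be the intervals containing the last point of $S$, and write $w_j=w_{I_j}$. When $a$ is replaced by $a\one_S$, a term of \eqref{norm} indexed by any other interval is unchanged or becomes zero. Put
$$
\alpha_j=|\Delta_{I_j}a|\ \ (j<h),\qquad \alpha_h=\Big(\frac1\ell\sum_{x\in I_h}|a_x^\circ|^p\Big)^{1/p},\qquad m_j=|\bar a|+\alpha_0+\dots+\alpha_j .
$$
For $j<h$ the mean of $a$ on either half of $I_j$ has modulus at most $m_j$, and the $L^p$ average of $a$ on $I_h$ is at most $m_h$.

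The set $S\cap I_j$ is a disjoint union of a subset of $I_h$ and of some of the intervals $I_k\setminus I_{k+1}$, $j\leq k<h$. On each of these sets $H_{I_j}$ is constant. Hence, with $M_j=\sum_{k\geq j}2^{j-k}m_k$, we have $|\overline{a\one_S}|\leq M_0$ and $|\Delta_{I_j}(a\one_S)|\leq M_j$, and the $L^p$ average of $(a\one_S)^\circ$ on $I_h$ is at most $2M_h$. The hypothesis gives
$$
w_jM_j\leq\sum_{k\geq j}2^{(j-k)/2}w_km_k,\qquad
w_km_k\leq2^{-\sigma k}|\bar a|+\sum_{i\leq k}2^{-\sigma(k-i)}w_i\alpha_i .
$$
Two applications of Young's inequality yield $\sum_j(w_jM_j)^p\leq C(p,\sigma)\wn a^p$.
\end{proof}

Next we describe the convolution kernels. For positive integers $n,q,L$, define sequences on $\Z$ by
\begin{equation}\label{uf}
u=\delta_0+\frac1n\sum_{l=1}^n\delta_{2l-1},\qquad
F(k)=\Big(1-\frac{\lceil|k|/L\rceil}{q+1}\Big)_+,\qquad f=\delta_0-\widetilde F,
\end{equation}
where $\widetilde z(k)=(-1)^kz(k)$. Then $\|u-\delta_0\|_p^p=n^{1-p}$ and $\|u\|_1=2$. The support of $f$ is $\{0<|k|\leq qL\}$, and $1/(q+1)\leq|f|\leq1$ there. Write $\nabla z=z-z(\cdot-1)$.

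\begin{Lem}\label{line}
\ 
\begin{enumerate}
\item[(i)] $\|u*\widetilde z\|_p\leq n\|\nabla z\|_p$ for every finitely supported $z$.
\item[(ii)] If $z=\sum_j\alpha_j\one_{I_j}$ with disjoint intervals $I_j\subset\Z$, then $\|u*\widetilde z\|_p\leq8n^{1/p}\|\alpha\|_p$.
\item[(iii)] $\|\nabla F\|_p\leq2q^{-1/p'}$ and $\|u*f-u\|_p\leq2nq^{-1/p'}$.
\end{enumerate}
\end{Lem}

\begin{proof}
We have $(u*\widetilde z)(k)=(-1)^kn^{-1}\sum_{l=1}^n\big(z(k)-z(k-2l+1)\big)$, which gives (i). In (ii), the modulus of this expression is at most $2\max|\alpha_j|$, where the maximum is over those $j$ for which $I_j$ meets $[k-2n+1,k]$ without containing it. Each $j$ occurs for at most $4n$ values of $k$. Finally, $F$ has $2q+2$ jumps, each of size $1/(q+1)$, so (iii) follows from (i).
\end{proof}

\begin{Lem}\label{axes}
Suppose $2^pmn^{1-p}\leq1$, and let $\kappa=u^{\otimes m}$ on $\Z^m$. Let $c_1,\dots,c_m$ be finitely supported sequences with values in a normed space, with $c_j(0)=0$. Put $c=\sum_{j,k}c_j(k)\delta_{ke_j}$ and $y_j=u*c_j$. Then $(\kappa*c)(0)=\sum_jy_j(0)$ and
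$$
\|\kappa*c\|_p\leq2\Big\|\sum_jy_j(0)\Big\|+6\Big(\sum_j\|y_j\|_p^p\Big)^{1/p}.
$$
If also $m\leq n^{1/p}$, then $\|\kappa*c\|_p\leq14\|c\|_p$.
\end{Lem}

\begin{proof}
Put $y_j'=y_j-y_j(0)u$, so that $y_j'(0)=0$ and $\|y_j'\|_p\leq3\|y_j\|_p$. Then
$$
(\kappa*c)(z)=\kappa(z)\sum_jy_j(0)+\sum_jy_j'(z_j)\prod_{i\neq j}u(z_i).
$$
We have $\|\kappa\|_p\leq2$. If $z$ has $\nu$ nonzero coordinates, the last sum has at most $\nu\leq2^{\nu-1}$ nonzero terms. By H\"older's inequality, the $p$th power of its $\ell^p$ norm is therefore at most
$$
(1+2^{p-1}n^{1-p})^{m-1}\sum_j\|y_j'\|_p^p\leq2\sum_j\|y_j'\|_p^p .
$$
The last assertion follows from $\|y_j(0)\|\leq n^{-1/p}\|c_j\|_p$ and $\|y_j\|_p\leq2\|c_j\|_p$.
\end{proof}

The following lemma supplies the distant functions that record Haar coefficients.

\begin{Lem}\label{kron}
Let $\lambda_x$, $x\in X$, be finitely many real numbers, linearly independent over $\mathbb Q$. Let $\mathcal P$ be a partition of $X$, let $\theta_x,s_0\in\R$, and let $\eta>0$. There exist $\zeta>0$, disjoint sets $S_I\subset(s_0,\infty)$ for $I\in\mathcal P$, and a nonnegative $G\in C_c^\infty(s_0,\infty)$ with $\|G\|_p\leq3$, such that the following holds. Each $S_I$ is a nonempty finite disjoint union of intervals of length $2\pi/\zeta$, and with $\psi_I=|S_I|^{-1/p}\one_{S_I}$,
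$$
\big\|\tau_{\lambda_x}G-\psi_I\cdot\big(1+\cos(\zeta\,\cdot-\theta_x)\big)\big\|_p<\eta\qquad(x\in I\in\mathcal P).
$$
\end{Lem}

\begin{proof}
Let the parts be $I_0,\dots,I_{P-1}$. By Kronecker's theorem choose $\zeta_0>0$ with $\zeta_0\lambda_x$ close to $j/P$ modulo $1$ for all $x\in I_j$ and all $j$. Let $S_j'$ be the set of $s\in[s_0+1,s_0+R]$ for which the fractional part of $\zeta_0s$ lies in $[j/P,(j+1)/P)$. If the approximation is good enough and $R$ is large, then for $x\in I_j$ the measure of $(S_0'+\lambda_x)\triangle S_j'$ is an arbitrarily small fraction of $|S_j'|$.

By Kronecker's theorem again, there are arbitrarily large $\zeta$ with every $\zeta\lambda_x$ as close as we wish to $\theta_x$ modulo $2\pi$. Obtain $S_{I_j}$ by shortening each component of $S_j'$ by less than $2\pi/\zeta$, so that its length becomes a multiple of $2\pi/\zeta$. Take for $G$ a smooth nonnegative approximation of $\psi_{I_0}(s)(1+\cos\zeta s)$.
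\end{proof}

We end with two standard facts.

\begin{Lem}\label{cyclic}
The translates of a nonzero $g\in C_c^\infty(\R)$ span a dense subspace of $L^p(\R)$.
\end{Lem}

\begin{proof}
Suppose $\phi\in L^{p'}$ and $\phi*g=0$. Then $\widehat\phi$ is supported in the zero set of the entire function $\widehat g$, which is discrete. Multiplying $\widehat\phi$ by a test function that isolates one zero gives the Fourier transform of an exponential polynomial in $L^{p'}$. This must vanish, since $p'<\infty$. Hence $\phi=0$.
\end{proof}

\begin{Lem}\label{pel}
Let $S\subset R\subset\R$ with $|S|>0$ and $|R\setminus S|>0$. Let $Y$ be the range of a projection of norm at most $C$ on $L^p(S)$. Then $L^p(R)=Y\oplus Z$, where the projection onto $Y$ has norm at most $C$, and $Z$ has a Schauder basis whose constant is bounded in terms of $C$ and $p$.
\end{Lem}

\begin{proof}
Let $Z'$ be the kernel of the given projection, and put $Z=Z'\oplus L^p(R\setminus S)$. We use Pe{\l}czy\'nski's decomposition method (see [AK]). Since $L^p\cong\ell^p(L^p)\cong\ell^p(Y\oplus Z')$,
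$$
Z\cong Z'\oplus\ell^p(Y\oplus Z')\cong\ell^p(Y\oplus Z')\cong L^p[0,1],
$$
with constants depending only on $C$ and $p$. The Haar system is a basis of the last space.
\end{proof}

\section{\bf Proof of Theorem \ref{main}}

In this section $C$ denotes constants that depend only on $p$. The main work is the construction of one block.

\begin{Prop}\label{block}
Let $g\in C_c^\infty(\R)$ with $\frac12\leq\|g\|_p\leq2$. Let $\Omega$ be a bounded interval, let $v\in L^p(\Omega)$ with $\|v\|_p=1$, and let $0<\varepsilon<1$. There exist $g'\in C_c^\infty(\R)$, a finite-dimensional space $Y\subset L^p(\R)$ of functions supported in a bounded set disjoint from $\Omega$, a basis $\xi_1,\dots,\xi_N$ of $\R v\oplus Y$, and real numbers $\lambda_1,\dots,\lambda_N$, such that
\begin{enumerate}
\item[(a)] $\|g'-g\|_p<\varepsilon$, $g'=g$ on $\Omega$, and $g'\geq0$ if $g\geq0$;
\item[(b)] $Y$ is the range of a projection on $L^p(\R)$ of norm at most $C$, and the basis constant of $\xi_1,\dots,\xi_N$ is at most $C$;
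\item[(c)] $\|\sum c_n(\tau_{\lambda_n}g'-\xi_n)\|_p\leq\varepsilon\|\sum c_n\xi_n\|_p$ for all scalars $c_n$.
\end{enumerate}
\end{Prop}

\begin{proof}
It suffices to obtain (c) with $C\varepsilon$ in place of $\varepsilon$. By Lemma \ref{cyclic} choose
$$
v_0=\frac1D\sum_{\nu=1}^D\beta_\nu\tau_{t_\nu}g\qquad\text{with }\ \|v-v_0\|_p<\varepsilon .
$$
By splitting a term we may assume that $D$ is a power of $2$ and that all $\beta_\nu\neq0$. Enlarge $\Omega$ so that it contains the supports of $g$ and of all $\tau_{t_\nu}g$.

\medskip
\noindent{\it Step 1. The index set and its norm.}
Fix an integer $b\geq10\max(p,p')$ depending only on $p$, and put $r=b^4$ and $\sigma=b^{-8}$. Let $m$ be a large power of $2$, and put
$$
n_0=m^b,\quad q_0=m^{b^2},\quad \ell=m^{b^3},\quad n_1=16\ell,\quad q_1=m^{b^7},\quad L=\ell m^{b^8},\quad K=2rq_0+1 .
$$
All estimates below are for sufficiently large $m$, and $o(1)$ refers to $m\to\infty$ with the preceding data fixed. Let $u_0,F_0,f_0$ be given by \eqref{uf} with parameters $(n_0,q_0,1)$, and $u_1,F_1,f_1$ with parameters $(n_1,q_1,L)$. Put
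$$
\kappa_0=u_0^{\otimes rm},\qquad \kappa_1=u_1^{\otimes K},\qquad \kappa=\kappa_0\otimes\kappa_1\quad\text{on }\ \Gamma=(\Z^m)^r\times\Z^K .
$$
Both $rmn_0^{1-p}$ and $Kn_1^{1-p}$ tend to $0$. Together with Lemma \ref{line}(iii), this gives
\begin{equation}\label{small}
\|\kappa-\delta_0\|_p=o(1),\qquad \|u_0*f_0-u_0\|_p=o(1),\qquad \|u_1*f_1-u_1\|_p\leq m^{-9b^6}.
\end{equation}

Let $X$ be the lexicographically ordered set of all $x=(i,k)$, where
$$
i=(\omega,k_1,\dots,k_r),\qquad \omega\in\{1,\dots,m\}^r,\qquad 0<|k_s|\leq q_0,\qquad 0<|k|\leq q_1L .
$$
Then $\#X=\ell2^h$ for an integer $h$, and we use the notation of Section 2. The set of $x$ with a given $i$ is called a \textit{run}. Each leaf lies in a run and consists of $\ell$ consecutive integers $k$. Define $h_0<h_1<h$ by
$$
2^{h_0}=m^r/D,\qquad 2^{h_1}=\#X/L\leq m^{2b^7}.
$$
Put $\beta_\omega=\beta_\nu$, $t_\omega=t_\nu$ and $g_\omega=\tau_{t_\nu}g$, where $\nu\equiv\omega_r\pmod D$. Each member of $\D_{h_0}$ consists of $D$ consecutive values of $\omega$, and on it $\nu$ takes every value once. Define
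$$
\rho_i=m^{-r}\beta_\omega f_0(k_1)\cdots f_0(k_r),\qquad c^*_x=\rho_if_1(k).
$$
Then $(-1)^kc_x^*$ is constant on each member of $\D_{h_1}$, and $m^{-2b^7}\leq|c^*_x|\leq m^{1-r}$. For $I\in\D_j$ with $j\geq h_1$, we write $|c_I^*|$ for the common value of $|c_x^*|$ on $I$.

Put $w_I=2^{-\sigma j}$ for $I\in\D_j$, $j\leq h_1$, and $w_I=\ell^{1/p}|c_I^*|$ for leaves. Between the levels $h_1$ and $h$, let the weights form a geometric progression along each branch. The weight at level $h_1$ lies in $[m^{-1},1]$, so its ratio to the weight of a leaf lies in $[m,m^{2b^7}]$. Since $h-h_1=b^8\log_2m$, we obtain
\begin{equation}\label{ratio}
2^\sigma\leq w_I/w_{I'}\leq2^{1/(2p)}\qquad\text{whenever $I'$ is a half of $I$.}
\end{equation}
Thus Lemma \ref{tree} applies, with a constant depending only on $p$. From now on, $a\in\R^X$ and $c\in\R^X$ are always related by $c_x=a_xc_x^*$, and we put $c^\circ_x=a_x^\circ c_x^*$. The last sum in \eqref{norm} equals $\|c^\circ\|_p^p$.

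\medskip
\noindent{\it Step 2. The convolution operator.}
Label the axes of $\Z^K$ by the integers in $[-rq_0,rq_0]$. For $x=(i,k)$ put
$$
\mu_i=(k_1e_{\omega_1},\dots,k_re_{\omega_r}),\qquad \chi_i=k_1+\dots+k_r,\qquad z_x=(\mu_i,ke_{\chi_i})\in\Gamma .
$$
The points $z_x$ are distinct and nonzero. Define $A:\R^X\to\ell^p(\Gamma;L^p(\Omega))$ by
$$
Aa=\sum_{x\in X}c_x\,\kappa(\cdot-z_x)\,g_\omega .
$$
We claim that, uniformly in $a$,
\begin{equation}\label{A}
\|Aa\|\leq C\wn a,\qquad \|(Aa)(0)-\bar av_0\|_p=o(1)\wn a,\qquad \|A\one-\delta_0v_0\|=o(1).
\end{equation}

Applying the last assertion of Lemma \ref{axes} in each of the $r$ factors $\Z^m$ gives
\begin{equation}\label{outer}
\Big\|\sum_i\alpha_i\,\kappa_0(\cdot-\mu_i)\,g_\omega\Big\|\leq C\|\alpha\|_p
\end{equation}
for all scalars $\alpha_i$. Regard $c_i=c_{(i,\cdot)}$ as a sequence on $\Z$, extended by zero, and put $y_i=u_1*c_i$. Apply Lemma \ref{axes} in the factor $\Z^K$, with values in $\ell^p(\Z^{rm};L^p(\Omega))$. The sequence on the axis $\chi$, after convolution with $u_1$, is $k\mapsto\sum_{\chi_i=\chi}y_i(k)\kappa_0(\cdot-\mu_i)g_\omega$. Hence, by \eqref{outer},
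\begin{equation}\label{y}
\|Aa\|\leq C\Big(\sum_i\|y_i\|_p^p\Big)^{1/p},\qquad \|(Aa)(0)\|_p\leq C\Big(\sum_i|y_i(0)|^p\Big)^{1/p}.
\end{equation}
Write $a=a^\flat+\sum_{h_0\leq j<h}a^{(j)}+a^\circ$, where $a^\flat$ is constant on the members of $\D_{h_0}$. We treat the pieces in turn.

\smallskip
(1) \textit{The piece $a^\circ$.} Here $\|y_i\|_p\leq2\|c_i^\circ\|_p$ and $|y_i(0)|\leq n_1^{-1/p}\|c_i^\circ\|_p$. By \eqref{y}, $\|Aa^\circ\|\leq C\wn a$ and $\|(Aa^\circ)(0)\|_p=o(1)\wn a$.

\smallskip
(2) \textit{The levels $h_1\leq j<h$.} By \eqref{ratio},
$$
s_j^*:=\Big(\sum_{I\in\D_j}|c_I^*|^p|\Delta_Ia|^p\Big)^{1/p}\leq\ell^{-1/p}2^{-\sigma(h-j)}\wn a .
$$
The sequence $(-1)^ka^{(j)}_xc^*_x$ is constant on each half of each $I\in\D_j$. So Lemma \ref{line}(ii) and \eqref{y} give $\|Aa^{(j)}\|\leq C\ell^{1/p}s_j^*$. Since $|y_i(0)|\leq\|c_i\|_\infty$ always holds, we also have $\|(Aa^{(j)})(0)\|_p\leq Cs_j^*$. Summing over $j$ gives the same two bounds as in (1).

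\smallskip
(3) \textit{The levels $h_0\leq j<h_1$.} Put $s_j=(\sum_{I\in\D_j}|\Delta_Ia|^p)^{1/p}$, so that $s_j\leq2^{\sigma j}\wn a\leq m\wn a$. We show that
\begin{equation}\label{mid}
\|Aa^{(j)}\|\leq m^{-2}s_j .
\end{equation}
There are $O(\log m)$ such levels, so their total contribution is then $o(1)\wn a$.

Suppose first that the members of $\D_j$ are contained in runs. Let $z_i$ be the restriction of $a^{(j)}$ to the run $i$, extended by zero to $\Z$. The corresponding coefficient sequence is $-\rho_i\widetilde{z_iF_1}$, and
$$
\|\nabla(z_iF_1)\|_p\leq\|\nabla z_i\|_p+2\|z_i\|_\infty .
$$
The $\ell^p$ norm of the right side over $i$ is at most $Cs_j$. By Lemma \ref{line}(i) and \eqref{y}, $\|Aa^{(j)}\|\leq Cm^{1-r}n_1s_j$, which implies \eqref{mid}.

Otherwise $a^{(j)}$ is constant on runs. For any $\alpha\in\R^X$ that is constant on runs, with values $\alpha_i$, put
$$
B\alpha=\sum_i\alpha_i\rho_i\,\kappa_0(\cdot-\mu_i)\,g_\omega .
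$$
In $A\alpha$, the factor on $\Z^K$ belonging to the run $i$ is $\kappa_1$ with one factor $u_1$ replaced by $u_1*f_1$. There are $m^r(2q_0)^r\leq m^{2b^6}$ runs, so \eqref{small} gives
\begin{equation}\label{AB}
\|A\alpha-B\alpha\otimes\kappa_1\|\leq m^{-3}\,\overline{|\alpha|}.
\end{equation}
For $\alpha=a^{(j)}$ we have $\overline{|\alpha|}\leq s_j$. Moreover, there is $0\leq s\leq r$ such that $\alpha$ depends only on $(\omega,k_1,\dots,k_s)$ and each $I\in\D_j$ contains at most $\max(2q_0,D)=2q_0$ values of this tuple. For fixed $\omega$, the contribution to $B\alpha$ is $m^{-r}\beta_\omega g_\omega$ times the tensor product of
\begin{itemize}
\item $u_0^{\otimes s}*\big(\alpha(\omega,\cdot)f_0^{\otimes s}\big)$, of norm at most $2^s\|\alpha(\omega,\cdot)\|_{\ell^p(\Z^s)}$;
\item $r-s$ factors $u_0*f_0$ and $rm-r$ factors $u_0$, of total norm $1+o(1)$.
\end{itemize}
Summing over the $m^r$ values of $\omega$ by H\"older's inequality, we get
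$$
\|B\alpha\|\leq C\max_\nu|\beta_\nu|\,m^{-r/p}(2q_0)^{1/p}s_j\leq m^{-3}s_j .
$$
With \eqref{AB}, this proves \eqref{mid}.

\smallskip
(4) \textit{The piece $a^\flat$.} It depends only on $\omega$, so the preceding description of $B$ applies with $s=0$. By \eqref{small}, each of the tensor products is $\delta_0+o(1)$ in $\ell^p$, and so is $\kappa_1$. Also $m^{-r}\sum_\omega a^\flat_\omega\beta_\omega g_\omega=\bar av_0$, by the choice of $h_0$. Thus \eqref{AB} gives
$$
\|Aa^\flat-\bar a\,\delta_0v_0\|=o(1)\,\overline{|a^\flat|},\qquad
\overline{|a^\flat|}\leq|\bar a|+\sum_{j<h_0}2^{-j/p}2^{\sigma j}\wn a\leq C\wn a .
$$
Since $\|v_0\|_p\leq2$, this completes the proof of \eqref{A}.

\medskip
\noindent{\it Step 3. Passing to the real line.}
Let $\Gamma_0\subset\Gamma$ be a finite set containing the supports of $\kappa$ and of all $\kappa(\cdot-z_x)$. Choose a homomorphism $\iota:\Gamma\to\R$ such that the intervals $\Omega+\iota(z)$, $z\in\Gamma_0$, are disjoint. Then $J\Phi=\sum_z\tau_{\iota(z)}\Phi(z)$ is an isometry of $\ell^p(\Gamma_0;L^p(\Omega))$ into $L^p(\R)$. Put
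$$
g_1=\sum_z\kappa(z)\tau_{\iota(z)}g .
$$
Then $g_1=g$ on $\Omega$, $\|g_1-g\|_p=o(1)$, and $g_1\geq0$ if $g\geq0$. For $\lambda_x=\iota(z_x)+t_\omega$ we have $\sum_xc_x\tau_{\lambda_x}g_1=JAa$. We now move the $\lambda_x$ slightly so that they become linearly independent over $\mathbb Q$. As $X$ is finite, we can do this so that
\begin{equation}\label{err1}
\Big\|\sum_xc_x\tau_{\lambda_x}g_1-JAa\Big\|_p\leq\varepsilon\wn a .
\end{equation}

\medskip
\noindent{\it Step 4. Recording the Haar coefficients.}
For $0\leq j\leq h$ let $N_j=\ell2^{h-j}$ be the size of the members of $\D_j$, and put
$$
\gamma_j=N_j^{-1/p'}2^{-(h-j)/(2p)} .
$$
If $x\in I\in\D_j$, then \eqref{ratio} gives $w_I\leq2^{(h-j)/(2p)}\ell^{1/p}|c_x^*|=\gamma_jN_j|c_x^*|$. So we can define $\theta_{j,x}\in[0,\pi]$ by
$$
\cos\theta_{j,x}=\frac{w_IH_I(x)}{\gamma_jN_jc_x^*}\quad(j<h),\qquad \theta_{h,x}=\frac\pi2 .
$$
For each $j$ apply Lemma \ref{kron} to the partition $\D_j$ and these angles, obtaining $G_j$, $\zeta_j$ and $S_I,\psi_I$ for $I\in\D_j$. We place the supports successively farther to the right, so that all the $S_I$ are disjoint and all the $S_I$ and $G_j$ lie to the right of $\Omega+\iota(\Gamma_0)$. Put
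$$
G=\sum_{j=0}^h\gamma_jG_j,\qquad g'=g_1+G .
$$
Since $G\geq0$ and $\|G\|_p\leq C\ell^{-1/p'}$, assertion (a) holds. If $\eta$ in Lemma \ref{kron} is small enough, then
\begin{equation}\label{err2}
\Big\|\sum_xc_x\tau_{\lambda_x}G-Ta\Big\|_p\leq\varepsilon\wn a ,
\end{equation}
where
$$
(Ta)(s)=\sum_{j=0}^h\sum_{I\in\D_j}\psi_I(s)\big(P_I+Q_I\cos\zeta_js+R_I\sin\zeta_js\big),
$$
$$
P_I=\gamma_j\sum_{x\in I}c_x,\qquad Q_I=\gamma_j\sum_{x\in I}c_x\cos\theta_{j,x},\qquad R_I=\gamma_j\sum_{x\in I}c_x\sin\theta_{j,x}.
$$
By construction $Q_I=w_I\Delta_Ia$ for $j<h$, and $Q_I=0$ for leaves. On each leaf, $\sin\theta_{j,x}$ is constant and $c-c^\circ$ is a multiple of $(-1)^k$. Hence $c$ may be replaced by $c^\circ$ in $P_I$ and $R_I$, and H\"older's inequality gives
$$
|P_I|,\ |R_I|\leq2^{-(h-j)/(2p)}\|c^\circ\one_I\|_p .
$$
Therefore $T\one=0$ and $\|Ta\|_p\leq C\wn a$.

\medskip
\noindent{\it Step 5. A left inverse.}
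Let $\mathcal E=\{a:\bar a=0\}$, with the norm $\wn\cdot$. Let $A'a$ be $Aa$ with its value at $0\in\Gamma$ replaced by zero, and define
$$
V:\mathcal E\to L^p(\R),\qquad Va=JA'a+Ta .
$$
Then $\|V\|\leq C$, and the functions in $Y=V\mathcal E$ are supported in a bounded set disjoint from $\Omega$. We construct $M:L^p(\R)\to\mathcal E$ with $\|M\|\leq C$ and $MV=\mathrm{id}$.

The numbers $P_I$ and $Q_I$ are recovered from $\phi=Va$ as
$$
P_I=|S_I|^{-1/p'}\int_{S_I}\phi(s)\,ds,\qquad Q_I=2|S_I|^{-1/p'}\int_{S_I}\phi(s)\cos\zeta_js\,ds .
$$
These functionals have norm at most $2$ and disjoint supports. For arbitrary $\phi\in L^p(\R)$, use them to define $M_1\phi$ as the element $a\in\mathcal E$ with $w_I\Delta_Ia=Q_I$ for all $I$ other than leaves, and with $c^\circ$ equal to the constant $\ell^{-1/p}P_I$ on each leaf $I$. This is legitimate because $1/c^*$ has mean zero on each leaf. Clearly $\|M_1\|\leq C$.

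Let $W\subset\ell^p(X)$ be the space of sequences whose sums over the even $k$ and over the odd $k$ both vanish on every leaf. If $c\in W$, then $a=a^\circ\in\mathcal E$ and $\wn a=\|c\|_p$. For any $a\in\mathcal E$, the coefficient sequence of $a-M_1Va$ is $c^\circ$ minus its means on the leaves. It lies in $W$, because $\sum_{x\in I}(-1)^kc_x^\circ=0$ on each leaf $I$. It remains to recover $c\in W$ from $Va$.

So let $c\in W$. Since $[-2n_1,-1]$ is a union of leaves in each run, $y_i(0)=0$ for all $i$. Fix $x=(i,k)$. A run $i'$ contributes to $(Aa)(z_x)$ the vector $\kappa_0(\mu_i-\mu_{i'})g_{\omega'}$, multiplied by $y_{i'}(k)$ if $\chi_{i'}=\chi_i$, and by $u_1(k)y_{i'}(0)=0$ otherwise. If $\chi_{i'}=\chi_i$, the coordinates of $\mu_i-\mu_{i'}$ have sum zero. As $\kappa_0$ is supported on vectors with nonnegative coordinates, only $i'=i$ contributes. Thus
\begin{equation}\label{read}
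(Aa)(z_x)=y_i(k)\,g_\omega .
\end{equation}
Next, $n_1(y_i(k)-c_i(k))$ is the sum of $c_i$ over the integers of one parity in $[k-2n_1+1,k-1]$. Only the leaves containing the two endpoints contribute to this sum. So, writing $y_x=y_i(k)$, we have
$$
\|y-c\|_{\ell^p(X)}\leq\frac{2}{n_1}\,\ell^{1/p}\ell^{1/p'}\|c\|_p=\frac18\|c\|_p .
$$
Let $\Pi$ be the projection onto $W$ that subtracts the even and odd means on each leaf. Its norm is at most $2$. Hence $c\mapsto\Pi y$ is within $1/4$ of the identity on $W$, and its inverse has norm at most $2$.

For $\phi\in L^p(\R)$ define $M_2\phi$ as follows. For each $x$, translate the restriction of $\phi$ to $\Omega+\iota(z_x)$ back to $\Omega$, and apply a functional of norm at most $2$ that equals $1$ on $g_\omega$. To the resulting element of $\ell^p(X)$ apply $\Pi$, then the inverse just found, and divide by $c^*$. Then $\|M_2\|\leq8$, and by \eqref{read}, $M_2Va=a$ whenever $c\in W$. The operator
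$$
M=M_1+M_2(\mathrm{id}-VM_1)
$$
is the required left inverse.

\medskip
\noindent{\it Step 6. Conclusion.}
The operator $VM$ is a projection onto $Y$ of norm at most $C$. Define $Ua=\bar av+V(a-\bar a)$. Since $v$ and $Y$ have disjoint supports, $U$ maps $\R^X$ onto $\R v\oplus Y$ and
$$
C^{-1}\wn a\leq\|Ua\|_p\leq C\wn a .
$$
Put $\xi_x=U(\one_{\{x\}}/c_x^*)$, so that $Ua=\sum_xc_x\xi_x$. By Lemma \ref{tree}, these vectors, in the order of $X$, have basis constant at most $C$. This proves (b). Finally, since $T\one=0$,
$$
JAa+Ta-Ua=\big((Aa)(0)-\bar av\big)+\bar a\,JA'\one .
$$
By \eqref{A} this has norm at most $(\varepsilon+o(1))\wn a$. Together with \eqref{err1} and \eqref{err2}, this gives (c) with $C\varepsilon$ in place of $\varepsilon$.
\end{proof}

\medskip
\noindent{\bf Proof of Theorem \ref{main}.}
Suppose first that $d=1$. Start with any $g_0\in C_c^\infty(\R)$ with $\|g_0\|_p=1$. Put $\Omega_0=R_0=[-1,1]$, $Y_0=\{0\}$ and $Z_0=L^p(R_0)$, and let $\{z_{0,l}\}_{l\geq1}$ be the normalized Haar basis of $Z_0$. Enumerate the pairs $(j,l)$ with $j\geq0$, $l\geq1$ as $(j(s),l(s))$, $s\geq1$, in such a way that $j(s)<s$ and, for each fixed $j$, the values of $l$ appear in increasing order.

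At stage $s$, apply Proposition \ref{block} to $g_{s-1}$, $\Omega_{s-1}$, the vector $v_s=z_{j(s),l(s)}$ and a number $\varepsilon_s$ specified below. We obtain $g_s$, a space $Y_s$, a basis of $E_s=\R v_s\oplus Y_s$, and the corresponding translations. Choose a bounded interval $\Omega_s\supset\Omega_{s-1}\cup[-s,s]$ so large that $R_s=\Omega_s\setminus\Omega_{s-1}$ contains a set carrying $Y_s$ and has positive measure outside that set. By Lemma \ref{pel}, $L^p(R_s)=Y_s\oplus Z_s$, where $Z_s$ has a normalized basis $\{z_{s,l}\}_{l\geq1}$ with constant at most $C$. This completes stage $s$.

The space $L^p(\R)$ is the $\ell^p$ sum of the spaces $L^p(R_j)$, so the $E_s$ span a dense subspace. Define $\Pi_s$ to be zero on $L^p(R_j)$ for $j>s$. For $j\leq s$, let it be the identity on $Y_j$ and, on $Z_j$, the partial sum projection onto those $z_{j,l}$ that occur among $v_1,\dots,v_s$. Then $\|\Pi_s\|\leq C$, and $\Pi_s$ fixes $E_1,\dots,E_s$ and annihilates the later spaces. Consequently the bases of $E_1,E_2,\dots$, listed one after another, form a Schauder basis $\{\xi_n\}_{n\geq1}$ of $L^p(\R)$. List the translations $\lambda_n$ in the same order.

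Let $K_t$ be a constant such that $\sum|c_n|\leq K_t\|\sum c_n\xi_n\|_p$ on $E_t$. We fix a small $\varepsilon_0<1/2$ and choose
$$
\varepsilon_s\leq2^{-s}\min\big(\varepsilon_0,\ \varepsilon_1/K_1,\ \dots,\ \varepsilon_{s-1}/K_{s-1}\big).
$$
Then the norms $\|g_s\|_p$ stay in $[\frac12,2]$, and $g_s$ converges in $L^p$ to a function $g$ with $\|g-g_0\|_p\leq\varepsilon_0$ and $\|g-g_s\|_p\leq\varepsilon_s/K_s$. Since $g=g_s$ on $\Omega_s$, the function $g$ is smooth. It is nonnegative if we choose $g_0\geq0$.

By Proposition \ref{block}(c), the linear map $S\xi_n=\tau_{\lambda_n}g$ satisfies $\|S\xi-\xi\|_p\leq2\varepsilon_s\|\xi\|_p$ for $\xi\in E_s$. Hence
$$
\|S-\mathrm{id}\|\leq\sum_{s\geq1}2\varepsilon_s\|\Pi_s-\Pi_{s-1}\|\leq C\varepsilon_0<1
$$
if $\varepsilon_0$ is small enough. So $S$ extends to an automorphism of $L^p(\R)$, and $\{\tau_{\lambda_n}g\}$ is a Schauder basis.

For $d>1$ we use the usual tensor product construction [GG]. Let $\{x_i\}$ and $\{x_j'\}$ be bases of $L^p(\R^{d-1})$ and $L^p(\R)$, with partial sum projections $S_N$ and $S_N'$. List the products $x_i\otimes x_j'$ in the order
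$$
(1,N),\dots,(N-1,N),\ (N,1),\dots,(N,N)\qquad(N=1,2,\dots).
$$
Their span is dense. Each partial sum projection has one of the forms
$$
S_{N-1}\otimes S'_{N-1}+S_i\otimes(S_N'-S_{N-1}'),\qquad S_{N-1}\otimes S'_N+(S_N-S_{N-1})\otimes S_j',
$$
and these are uniformly bounded on $L^p(\R^d)$ by Fubini's theorem. By induction, the translates of $g^{\otimes d}$ by the points of $\{\lambda_n\}^d$, suitably ordered, form a Schauder basis of $L^p(\R^d)$. \qed

\section{\bf Absolutely continuous measures}

\noindent{\bf Proof of Theorem \ref{measure}.}
Take $g$ and $\{\lambda_n\}$ from Theorem \ref{main} with $p=2$, normalize so that $\|g\|_2=1$, and put $\varphi=|\widehat g|^2$. By Plancherel's theorem, the functions $e^{-2\pi i\langle\lambda_n,\cdot\rangle}\widehat g$ form a Schauder basis of $L^2(\R^d)$. Their completeness forces $\widehat g\neq0$ almost everywhere. Hence $f\mapsto f\widehat g$ is a unitary map of $L^2(\varphi\,dx)$ onto $L^2(\R^d)$, and the exponentials with frequencies $-\lambda_n$ form a Schauder basis of $L^2(\varphi\,dx)$.

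If the basis constant is $K$, then $\|\tau_{\lambda_n}g-\tau_{\lambda_{n'}}g\|_2\geq1/K$ for $n\neq n'$. By continuity of translation, the $\lambda_n$ are separated.

Now let $\varphi_0$ be an even probability density on $\R$. The inverse Fourier transform of $\sqrt{\varphi_0}$ is real. We may start the construction of Section 3 from a real $g_0$ close to it, and take $\varepsilon_0$ small. Then $\|\varphi-\varphi_0\|_1\leq2\|\widehat g-\sqrt{\varphi_0}\|_2$ is as small as we wish. \qed

\section{\bf Remarks and open questions}

The bases of Theorem \ref{main} are necessarily conditional, and the proof shows where this enters. For $p=2$, the norm \eqref{norm} is the ordinary $L^2$ norm when the weights decrease by the factor $2^{1/2}$ at every level. Part (3) of Step 2 requires them to decrease much more slowly, and Lemma \ref{tree} shows that any fixed geometric rate still controls the partial sums. Similarly, $\|\kappa\|_1=2^{rm+K}$ is very large, in agreement with the theorem of [DH] that the generator cannot be integrable when $p=2$.

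Our parameters depend on $p$ and degenerate as $p\to1$.

\medskip
\noindent\textbf{Q1:} Can one sequence of translates be a Schauder basis of $L^p(\R)$ for all $1<p<\infty$?
\medskip

The translations in each block are rationally independent. For $p>2$, the integer translates of one function can be complete in $L^p(\R)$ [AO].

\medskip
\noindent\textbf{Q2:} For $p>2$, does $L^p(\R)$ have a Schauder basis of integer translates?
\medskip

Finally, Theorem \ref{measure} shows that the size of the support is no obstruction to a Schauder basis of exponentials. Its shape might still be one.

\medskip
\noindent\textbf{Q3:} Is every set of positive measure of the form $\{\varphi>0\}$ for some density $\varphi$ such that $L^2(\varphi\,dx)$ has a Schauder basis of exponentials?

\end{document}
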